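# Corner growth in higher dimensions and random tensors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the corner growth model in $\mathbb Z^d$. In two dimensions its growth time has the law of the squared norm of a Gaussian matrix. We prove that in every dimension the growth time along the diagonal is asymptotically at most the squared norm of a Gaussian tensor of order $d$, and that the two constants agree to high order as $d\to\infty$. The bound comes from an explicit inequality that replaces the Burke property. For $d=3$ we also find the exact behaviour of the limit shape at the coordinate planes.

**Mathematics Subject Classification.** 60K35, 82C22, 60B20, 82D30.

**Keywords.** Corner growth, last-passage percolation, limit shape, random tensors, directed landscape.

## 1. Introduction and results

The planar corner growth model is exactly solvable. Rost [Ro] found its limit shape. Johansson [Jo] showed that its growth times are distributed as largest eigenvalues of complex Wishart matrices, and that they have Tracy–Widom fluctuations.

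In three or more dimensions even the limit shape is unknown. It exists and is continuous up to the boundary [Ma], and an explicit formula has been conjectured by Olejarz, Krapivsky, Redner and Mallick [OKRM]. See [BSV] for estimates of shape functions up to constant factors, and [RS] for growth on general partially ordered sets. In this paper we show that the connection with random matrices survives in every dimension as an inequality.

Let $w(v)$, $v\in\mathbb Z_+^d$, be independent exponential random variables with mean 1. An *up path* is a lattice path with steps in $\{e_1,\dots,e_d\}$. For $\mathbf n=(n_1,\dots,n_d)$ set
$$
H(\mathbf n)=\max_\pi\sum_{v\in\pi}w(v),\tag{1.1}
$$
where $\pi$ runs over the up paths from $\mathbf 1=(1,\dots,1)$ to $\mathbf n$. If unit cubes are deposited at rate 1 in each inner corner of an initially empty orthant, then $H(\mathbf n)$ is the time at which the cube $\mathbf n$ arrives. We write $G(\mathbf n)$ for (1.1) when the weights are geometric, $\mathbb P[w(v)=k]=(1-q)q^k$, $k\ge0$.

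The limit
$$
h_d(x)=\lim_{N\to\infty}\frac1N\,\mathbb E\,H(\lceil Nx\rceil),\qquad x\in(0,\infty)^d,
$$
exists and is also an almost sure limit. It is increasing, concave, symmetric and homogeneous of degree one [Ma]. The limit shape is $\{h_d\le1\}$, and $h_2(x,y)=(\sqrt x+\sqrt y)^2$.

**Theorem 1.1.** *Let $d\ge1$ and $\mathbf n\in\mathbb Z_+^d$. If $s,r_1,\dots,r_d>0$ and $s+r_1+\dots+r_d=1$, then*
$$
\mathbb E\,e^{sH(\mathbf n)}\le\frac1{1-s}\prod_{i=1}^d\Big(1+\frac s{r_i}\Big)^{n_i-1}.\tag{1.2}
$$
*If $s>0$, $p_1,\dots,p_d\in(0,1)$ and $p_1\cdots p_d=qe^s$, then*
$$
\mathbb E\,e^{sG(\mathbf n)}\le\frac{1-q}{1-qe^s}\prod_{i=1}^d\Big(\frac{1-p_ie^{-s}}{1-p_i}\Big)^{n_i-1}.\tag{1.3}
$$

The theorem is proved in section 2. For $d=2$, bounds of this form follow from an identity of Rains [Ra], which is derived in [EJS] from the Burke property of the stationary model [BCS]. No explicit stationary model is known for $d\ge3$.

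By Jensen's inequality, (1.2) gives
$$
h_d(x)\le\inf_{s+r_1+\dots+r_d=1}\ \frac1s\sum_{i=1}^dx_i\log\Big(1+\frac s{r_i}\Big).\tag{1.4}
$$
Letting $s\to0$ we get $h_d(x)\le(\sum_i\sqrt{x_i})^2$, so (1.4) is an equality for $d=2$.

On the diagonal the right hand side of (1.4) is a known constant. Let $T_N$ be an $N\times\dots\times N$ tensor of order $d$ with independent real standard Gaussian entries, and let
$$
\|T_N\|=\max_{|u_1|=\dots=|u_d|=1}|\langle T_N,u_1\otimes\dots\otimes u_d\rangle|
$$
be its injective norm. By Dartois and McKenna [DM] and Bates and Sohn [BS, corollary 2.11], $\|T_N\|^2/N\to d\,E_0(d)^2$ in probability. Here $E_0(d)$ is the ground state energy of the spherical pure $d$-spin glass [ABC]. We have $E_0(2)=\sqrt2$. For $d\ge3$, $E_0(d)$ is the unique zero in $(E_\infty,\infty)$ of
$$
\Theta(E)=\frac12\log(d-1)-\frac{d-2}{4(d-1)}E^2-\frac2{E_\infty^2}\int_{E_\infty}^E\sqrt{z^2-E_\infty^2}\,dz,\qquad E_\infty=2\sqrt{\frac{d-1}d}.\tag{1.5}
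$$

**Theorem 1.2.** *For every $d\ge2$,*
$$
h_d(\mathbf 1)=\lim_{N\to\infty}\frac{H(N,\dots,N)}N\ \le\ \lim_{N\to\infty}\frac{\|T_N\|^2}N=d\,E_0(d)^2.\tag{1.6}
$$
*There is an absolute constant $C$ such that for all $d\ge3$,*
$$
0\le E_0(d)^2-\frac{h_d(\mathbf 1)}d\le C\Big(\frac{\log\log d}{\log d}\Big)^2.\tag{1.7}
$$

The upper bound on $h_d(\mathbf 1)$ is proved in section 2 and the lower bound in section 3.

For $d=3$, the choice $s=3/8$ in (1.4) gives $h_3(\mathbf 1)\le8\log(14/5)<8.237$. Simulations give $7.93$ [SR], and the union bound over paths gives $9.87$. In high dimensions the union bound for $h_d(\mathbf 1)/d$ exceeds $E_0(d)^2$ by $(1+o(1))/\log d$. Thus (1.7) is precise enough to separate the two constants.

Our next result describes how the three-dimensional shape meets a coordinate plane. By [Jo, theorem 1.6], the planar time $H(\lceil Nx\rceil,\lceil Ny\rceil)$ has Tracy–Widom fluctuations on the scale $\sigma(x,y)N^{1/3}$, where
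$$
\sigma(x,y)=(xy)^{-1/6}(\sqrt x+\sqrt y)^{4/3}.
$$

**Theorem 1.3.** *There is a constant $\kappa\in(0,\infty)$ such that for all $x,y>0$,*
$$
h_3(x,y,\epsilon)=(\sqrt x+\sqrt y)^2+\kappa\,\sigma(x,y)\,\epsilon^{2/3}+o(\epsilon^{2/3})\qquad\text{as }\epsilon\to0.\tag{1.8}
$$

The theorem is proved in section 4, where $\kappa$ is expressed through last passage across independent directed landscapes. It is the three-dimensional counterpart of the square root law at the axes of planar shapes, see [GW] and [Ma]. The formula of [OKRM] predicts (1.8) with $\kappa=3\cdot2^{-2/3}$.

On the diagonal, the conjecture [OKRM, equation (12)] says that $h_d(\mathbf 1)/d$ equals
$$
a_d=\prod_{p=1}^{d-1}\Big(1+\frac1p\Big)^{(-1)^{p+1}\binom{d-1}p}.
$$

**Corollary 1.4.** *The conjecture of [OKRM] is false for $d=6$ and for all sufficiently large $d$.*

*Proof.* We have $a_6=32(8/9)^{10}(4/5)^5(6/5)>3.87$. On the other hand, (1.4) with $s=5/8$ gives $h_6(\mathbf 1)/6\le\frac85\log11<3.84$.

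For general $d$, write $\log(1+1/p)=\int_0^1(p+u)^{-1}du$ and sum the partial fractions. Since $1+u/j\ge(1+1/j)^u$ for $0\le u\le1$,
$$
\log a_d=\int_0^1\Big(1-\prod_{j=1}^{d-1}\frac j{j+u}\Big)\frac{du}u\ge\int_0^1\frac{1-d^{-u}}u\,du\ge\log\log d+\gamma,
$$
where $\gamma$ is Euler's constant. So $a_d\ge e^\gamma\log d$, whereas $E_0(d)^2\sim\log d$ by lemma 2.2 below. $\square$

Theorem 1.1 also applies to Ulam's problem in higher dimensions. Bollobás and Winkler [BW] showed that the length of the longest chain among $n$ uniform points in $[0,1]^d$, divided by $n^{1/d}$, converges in probability to a constant $c_d$. Pittel [Pi] has recently given an explicit upper bound smaller than $e$. The following bound is exact for $d=2$.

**Corollary 1.5.** *For every $d\ge2$,*
$$
c_d\le\inf_{s>0}\frac ds\,e^{s/d}(1-e^{-s}).
$$
*In particular $c_2\le2$, $c_3<2.525$ and $c_4<2.659$.*

*Proof.* Take a Poisson process of intensity $\lambda$ in the unit cube, and let $L_\lambda$ be the length of its longest chain. Cut the cube into $M^d$ equal cells and put $q=1-e^{-\lambda/M^d}$. A cell contains at least $k$ points with probability at most $q^k$. Hence $L_\lambda$ is stochastically smaller than $G(M,\dots,M)$. Use (1.3) with $p_i=(qe^s)^{1/d}$ and let $M\to\infty$ to get
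$$
\mathbb E\,e^{sL_\lambda}\le\exp\big(d\lambda^{1/d}e^{s/d}(1-e^{-s})\big).
$$
Since $L_\lambda/\lambda^{1/d}\to c_d$ in probability, the bound follows. The numerical values come from $s\to0$, $s=2.15$ and $s=3.6$. $\square$

**Remark 1.6.** We do not determine $h_d$ exactly for any $d\ge3$, and we do not compute $\kappa$. In particular our bounds do not exclude the conjectured value $h_3(\mathbf 1)=8$, although the simulations in [SR] contradict it.

**Conjecture 1.7.** Let $T$ be an $n_1\times\dots\times n_d$ tensor with independent complex Gaussian entries, $\mathbb E|T_v|^2=1$. We may take $w(v)=|T_v|^2$. Then $H(\mathbf n)$ is the maximum of $|\langle T,u\rangle|^2$ over unit tensors $u$ supported on an up path, while $\|T\|^2$ is the maximum over unit tensors of rank one. For $d=2$ the two maxima have the same law [Jo, proposition 1.4]. We conjecture that $H(\mathbf n)$ is stochastically smaller than $\|T\|^2$ for all $d$ and all finite $\mathbf n$.

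## 2. The comparison inequality

### 2.1 Adding a corner

As in the proof of the planar Burke property [BCS], we add one corner at a time. The stationary model is replaced by a sum of $d$ independent random walks.

Let $\eta_i(j)$, $1\le i\le d$, $j\ge1$, be independent of each other and of the weights. In the exponential case $\eta_i(j)$ is exponential with rate $r_i$. In the geometric case $\mathbb P[\eta_i(j)=k]=(1-p_i)p_i^k$. Set
$$
B(v)=\sum_{i=1}^d\sum_{j=1}^{v_i-1}\eta_i(j).
$$

A *diagram* is a finite set $D\subset\mathbb Z_+^d$ such that $u\le v\in D$ implies $u\in D$, the order being coordinatewise. An *exit path* of $D$ is an up path from $\mathbf 1$ that ends at its first point outside $D$. Define
$$
M(D)=\max_\pi\Big(\sum_{u\in\pi\cap D}w(u)-B(\text{endpoint of }\pi)\Big),
$$
where $\pi$ runs over the exit paths of $D$. Thus $M(\emptyset)=0$.

**Lemma 2.1.** *If $c\notin D$ and both $D$ and $D\cup\{c\}$ are diagrams, then*
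$$
\mathbb E\,e^{sM(D\cup\{c\})}\le\mathbb E\,e^{sM(D)}.
$$

*Proof.* Let $m=\min_i\eta_i(c_i)$. By lack of memory, $m$ is independent of the vector $(\eta_i(c_i)-m)_{i=1}^d$. It is exponential with rate $1-s$ in the first case and geometric with parameter $qe^s$ in the second. In both cases, for $f\ge0$,
$$
\mathbb E[e^{-sm}f(m)]=\mathbb E[e^{-sm}]\ \mathbb E f(w'),\tag{2.1}
$$
where $w'$ is an independent copy of $w=w(c)$. Condition on the vector $(\eta_i(c_i)-m)_i$, on all other $\eta_i(j)$, and on all weights except $w$. Then
$$
B(v)=B_0(v)+k(v)m,\qquad k(v)=\#\{i:v_i>c_i\},
$$
where $B_0$ is fixed by the conditioning. In particular $B(c)$ is fixed and $\min_iB(c+e_i)=B(c)+m$.

Let $A$ be the contribution to $M(D)$ of the exit paths that end at $c$. It is fixed by the conditioning. Every other exit path ends at a point $v\notin D\cup\{c\}$. Since $D\cup\{c\}$ is a diagram, $v\not\le c$, and so $k(v)\ge1$. The contribution of these paths therefore has the form $b(m)-m$, where $b$ is a *non-increasing* function. If there are no such paths we put $b\equiv-\infty$.

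The exit paths of $D\cup\{c\}$ are obtained by extending each path that ends at $c$ by one step and keeping the others. Hence
$$
M(D)=\max(A+m,b(m))-m,\qquad M(D\cup\{c\})=\max(A+w,b(m))-m.
$$
Put $F(x,y)=\exp(s\max(A+x,b(y)))$. By (2.1) it suffices to show that $\mathbb EF(w,w')\le\mathbb EF(w',w')$. Since $w$ and $w'$ are independent with the same law, this follows from
$$
F(x,y)+F(y,x)\le F(x,x)+F(y,y).\tag{2.2}
$$
To prove (2.2), let $x\ge y$, so that $b(x)\le b(y)$. Then $F(x,y)$ equals the larger of $F(x,x)$ and $F(y,y)$, and $F(y,x)$ is at most the smaller. $\square$

The box $D=\{v:v\le\mathbf n\}$ can be built from $\emptyset$ one point at a time, so $\mathbb E\,e^{sM(D)}\le1$. Considering only exit paths through $\mathbf n$, we get
$$
M(D)\ge\max_{\pi:\mathbf 1\to\mathbf n}\sum_{v\in\pi}w(v)-B(\mathbf n)-\min_i\eta_i(n_i).
$$
The three terms on the right are independent. In the exponential case,
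$$
\mathbb E\,e^{-s\eta_i(j)}=\frac{r_i}{r_i+s},\qquad\mathbb E\,e^{-s\min_i\eta_i(n_i)}=1-s.
$$
In the geometric case these expectations are $(1-p_i)/(1-p_ie^{-s})$ and $(1-qe^s)/(1-q)$. This proves theorem 1.1.

### 2.2 The constant on the diagonal

Set
$$
\Lambda(s)=\log\frac{1+(d-1)s}{1-s},\qquad0<s<1.
$$
Taking $r_i=(1-s)/d$ in (1.4) gives $h_d(\mathbf 1)\le d\Lambda(s)/s$. The next lemma therefore proves (1.6).

**Lemma 2.2.** *We have $\inf_{0<s<1}\Lambda(s)/s=E_0(d)^2$. Moreover $\log d\le E_0(d)^2\le(1+o(1))\log d$ as $d\to\infty$.*

*Proof.* For $d=2$ the infimum is $2$. Let $d\ge3$ and $s_1=(d-2)/(2d-2)$. The derivative
$$
\Lambda'(s)=\frac d{(1+(d-1)s)(1-s)}
$$
decreases on $(0,s_1)$. Since $\Lambda(0)=0$, so does $\Lambda(s)/s$.

For $s\ge s_1$ define $t\ge1$ by $e^{\Lambda(s)}=(d-1)t$, and put $E=\sqrt{\Lambda'(s)}$. Then
$$
E=\frac{E_\infty}2\big(t^{1/2}+t^{-1/2}\big),\qquad s\Lambda'(s)=\frac{(d-1)t+d-2-t^{-1}}d.
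$$
Substituting in (1.5) gives
$$
2\Theta(E)=\log((d-1)t)-\frac{d-2}{2d}\,\frac{(1+t)^2}t-\frac{t-t^{-1}}2=\Lambda(s)-s\Lambda'(s).
$$
Thus $(\Lambda(s)/s)'=-2\Theta(E)/s^2$. As $s$ increases from $s_1$ to $1$, $E$ increases from $E_\infty$ to $\infty$, and $\Theta$ is decreasing. The minimum is therefore attained at $E=E_0(d)$, where $\Lambda(s)/s=\Lambda'(s)=E_0(d)^2$.

By concavity, $\Lambda(s)\ge\log(1+(d-1)s)\ge s\log d$, which gives the lower bound. The upper bound follows by taking $s=1-1/\log d$. $\square$

## 3. The lower bound in high dimensions

In this section we prove the second inequality in (1.7). We use a second moment argument with a barrier, of the kind that is standard for branching random walks. Paths that differ only at a point of small weight must be counted once, and this accounts for the difference between $E_0(d)^2$ and the union bound.

We may assume that $d$ is large. Constants $C,C_1,C_2$ are absolute. Set
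$$
L=\log d,\quad a=E_0(d)^2,\quad m=\lceil L^6\rceil,\quad\tau=3\log m,\quad\delta=(\tau/L)^2,
$$
and let $d_0=\lfloor d/L^2\rfloor$, $d'=d-d_0$. By lemma 2.2, $L\le a\le2L$. Translate the lattice so that paths start at the origin, and identify a subset of $\{1,\dots,d\}$ with its indicator vector.

A *chain* is a sequence $\emptyset=v_0\subset v_1\subset\dots\subset v_m\subset\{1,\dots,d'\}$ with $\ell_k=|v_k\setminus v_{k-1}|\in\{1,2\}$. If $\ell_k=2$, there are two *intermediate points* between $v_{k-1}$ and $v_k$. Step $k$ is *admissible* if $w(v_k)>\tau$ and its intermediate points, if any, have weights at most $\tau$. Put
$$
Y_k=w(v_k)+(\text{the larger intermediate weight})-a\ell_k,
$$
where the middle term is zero if $\ell_k=1$. The chain is *good* if all its steps are admissible and
$$
|Y_1+\dots+Y_k|\le W:=C_1L\sqrt m,\qquad1\le k\le m.\tag{3.1}
$$
Note that $W\le C_1m\delta$.

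**Lemma 3.1.** *For suitable $C_1$ and $C_2$, a good chain exists with probability at least $e^{-C_2m\delta}$.*

*Proof.* For $s=1-\varepsilon\in[0,1)$ define
$$
\Xi(s)=\sum_{\ell=1,2}\binom{d'}\ell\,\mathbb E_\ell[e^{sY};\text{admissible}]=\frac{e^{-\varepsilon\tau}}\varepsilon\Big(d'e^{-sa}+d'(d'-1)e^{-2sa}J\Big).
$$
Here $\mathbb E_\ell$ refers to one step of length $\ell$, and $J=\int_0^\tau e^{-\varepsilon x}(1-e^{-x})\,dx$.

Dividing by $\Xi(s)$ defines a tilted law for $(\ell,Y)$, under which the weight of the endpoint is $\tau$ plus an exponential variable with mean $1/\varepsilon$. The tilted mean of $Y$ lies between $\tau+1/\varepsilon-2a$ and $2\tau+1/\varepsilon-a$. It is negative at $s=0$ and positive near $s=1$. Fix $s$ so that it vanishes, and write $\Xi=\Xi(s)$.

Then $a-2\tau\le1/\varepsilon\le2a$, so the tilted variance of $Y$ is at most $CL^2$. By Kolmogorov's inequality we can choose $C_1$ so that $m$ independent tilted steps satisfy (3.1) with probability at least $1/2$.

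By lemma 2.2, $e^{-sa}\ge\varepsilon/(1+(d-1)s)$. Hence
$$
(d'-1)e^{-sa}\ge\varepsilon(1+\varepsilon)(1-C/L^2).
$$
Also $J\ge\tau-1-\varepsilon\tau^2$. Therefore
$$
\Xi\ge e^{-\varepsilon\tau}(1+\varepsilon)\big(1+\varepsilon(\tau-1)\big)(1-C\delta)\ge e^{-C\delta}.\tag{3.2}
$$

Let $X$ be the number of good chains. Since $m^2/d\to0$, at least $\frac12\prod_k\binom{d'}{\ell_k}$ chains have given step lengths $\ell_1,\dots,\ell_m$. Different steps of a chain involve different points. Changing to the tilted law, we obtain
$$
\mathbb EX\ge\tfrac14\,\Xi^me^{-W}.\tag{3.3}
$$

For the second moment, fix a chain $(v_k)$. Condition on the weights at $v_1,\dots,v_m$ and at its intermediate points, and suppose that the chain is good. For any chain $(v'_j)$, let $k$ be the last index with $v'_k\subset v_m$. We count its first $k$ steps and its continuation separately.

From a subset of $v_m$ there are at most $4m^2$ steps that stay inside $v_m$. A point other than $v_1,\dots,v_m$ has weight above $\tau$ with conditional probability at most $e^{-\tau}=m^{-3}$, independently for different points. From $v_j$, the only admissible step into $\{v_1,\dots,v_m\}$ is the one to $v_{j+1}$, because a step to $v_{j+2}$ would have $v_{j+1}$ as an intermediate point. From any other point there are at most two steps into this set.

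Count an initial piece once if it ends at some $v_j$, and twice otherwise. By the preceding paragraph, the expected count of admissible initial pieces with $k$ steps is at most $(1+8/m)^k\le e^8$.

Now condition on the weights at all subsets of $v_m$. If $k<m$ and $(v'_j)$ is good, then $\sum_{j>k}Y'_j\ge-2W$. The weight at $v'_{k+1}$ and all weights in later steps are independent of the conditioning. Bound the intermediate weights in step $k+1$ by $\tau$, and use $J\ge1$. Markov's inequality for $\exp(s\sum_{j>k}Y'_j)$ then shows that the expected number of good continuations is at most $e^{2W+\tau}\,\Xi^{m-k}$. Summing over $k$,
$$
\mathbb EX^2\le(m+1)\,e^{8+2W+\tau}\max(1,\Xi)^m\,\mathbb EX.
$$
The lemma follows from this, (3.2), (3.3) and $\mathbb P[X>0]\ge(\mathbb EX)^2/\mathbb EX^2$. $\square$

We amplify this probability using the last $d_0$ directions. Let $k_0=\lceil2C_2m\delta/L\rceil$. The number of sets $A\subset\{d'+1,\dots,d\}$ of size $k_0$ is at least
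$$
(d_0/k_0)^{k_0}\ge e^{k_0L/2}\ge e^{C_2m\delta}.
$$
Chains translated by different sets $A$ use disjoint points. Hence, with probability at least $1/2$, some translate contains a good chain.

We now build an infinite up path in stages. Suppose a stage starts at $u$, and examine the weights in $u+\{0,1\}^d$. If there is a good chain starting at some $u+A$, choose one by a fixed rule. Go to $u+A$ and follow the chain through the better intermediate points. Whether or not there is such a chain, end the stage with two steps in direction $e_1$.

Different stages examine disjoint sets of weights, so they are independent and identically distributed. Let $\Delta$ be the displacement in one stage, $|\Delta|$ its number of steps, and $\omega$ the weight collected along the chain, with $\omega=0$ if there is none. Then $\mathbb E|\Delta|\ge m/2$ and
$$
\omega-a|\Delta|\ge-W-a(k_0+2)\ge-Cm\delta.
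$$
Thus $\mathbb E\omega\ge(a-C\delta)\,\mathbb E|\Delta|$.

Since the weights are non-negative, the law of large numbers gives $h_d(x)\ge\mathbb E\omega$ whenever $x$ exceeds $\mathbb E\Delta$ in every coordinate. By concavity and symmetry, $h_d(x)\le(x_1+\dots+x_d)\,h_d(\mathbf 1)/d$. Letting $x\to\mathbb E\Delta$, we find $h_d(\mathbf 1)/d\ge a-C\delta$. This completes the proof of theorem 1.2.

## 4. The shape near a coordinate plane

In this section we prove theorem 1.3. By homogeneity we may take $(x,y)=\xi=(\alpha^2,\beta^2)$ with $\alpha,\beta>0$ and $\alpha+\beta=1$. Write $\sigma=\sigma(\xi)$. Constants may depend on $\xi$.

We use the coordinates
$$
\ell(v)=\frac{v_1}\alpha+\frac{v_2}\beta,\qquad z(v)=\frac{v_1}{\alpha^2}-\frac{v_2}{\beta^2}
$$
on $\mathbb R^2$. Then $\ell(\xi)=1$ and $z(\xi)=0$, and in the quadrant
$$
0\le\ell(v)-h_2(v)\le Cz(v)^2/\ell(v).\tag{4.1}
$$

Regard the weights as independent layers $w_k(v)$, $v\in\mathbb Z^2$, $k\ge1$. Let $\bar H_k(u,v)$ be the last-passage time from $u$ to $v$ in layer $k$, both endpoints included, minus $\ell(v-u)$. It equals $-\infty$ unless $u\le v$. Set
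$$
\bar H^K(u,v)=\max_{u=u_0\le u_1\le\dots\le u_K=v}\ \sum_{k=1}^K\bar H_k(u_{k-1},u_k).
$$
Then $H(v_1+1,v_2+1,K)$ has the law of $\ell(v)+\bar H^K(0,v)$.

### 4.1 Estimates on the lattice

Apply (1.2) with $d=2$, $s=n^{-1/3}$, $r_1=\alpha\pm2s-s/2$ and $r_2=\beta\mp2s-s/2$. A Taylor expansion gives, for all large real $n$ and all $v$,
$$
\mathbb E\exp\big(n^{-1/3}\bar H_1(0,v)\big)\le2\exp\big(C\ell(v)/n-2|z(v)|/n^{2/3}\big).\tag{4.2}
$$
We also need a lower tail estimate, which follows from [Jo, proposition 1.4] and [LR, theorem 2]. For lattice points $v$ in a closed cone inside the open quadrant, and $b\ge0$,
$$
\mathbb P\big[H(v)\le h_2(v)-b\,\ell(v)^{1/3}\big]\le Ce^{-cb}.\tag{4.3}
$$

Let $T^{2/3}\le Z\le c_0T$, where $c_0$ is a small constant. Divide $\mathbb Z^2$ into the cells
$$
Q_{ij}=\{v:\ iT\le\ell(v)<(i+1)T,\ \ jZ\le z(v)<(j+1)Z\}.
$$
We say that $Q_{i'+i,j'+j}$ has *offset* $(i,j)$ from $Q_{i'j'}$. Let $V_{ij}$ be the set of lattice points within distance 2 of the point with $\ell=(i+3)T$ and $z=jZ$.

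The next lemma is a maximal inequality of Ottaviani type. Similar comparisons between box-to-box and point-to-point times are used in [BSS].

**Lemma 4.1.** *If $Q'$ has offset $(i,j)$ from $Q$, then for all $K\ge1$ and $s>0$,*
$$
\mathbb E\max_{u\in Q,\,v\in Q'}e^{s\bar H^K(u,v)}\le4e^{CsZ^2/T}\max_{v\in V_{ij}}\mathbb E\,e^{s\bar H^K(0,v)},
$$
*where $C$ depends only on $\xi$.*

*Proof.* Let $Q=Q_{i'j'}$. Let $q^-$ and $q^+$ be lattice points nearest to the points whose $(\ell,z)$-coordinates are $((i'-1)T,j'Z)$ and $((i'+i+2)T,(j'+j)Z)$. Then $q^+-q^-\in V_{ij}$. Since $T^{1/3}\le Z^2/T$, (4.1) and (4.3) show that for each $v\in Q'$,
$$
\mathbb P\big[\bar H_K(v,q^+)-w_K(v)\ge-CZ^2/T\big]\ge\tfrac12.
$$
This event depends only on weights at points lexicographically after $v$. It is therefore independent of the event that $v$ is the lexicographically first point of $Q'$ with $\max_{u\in Q}\bar H^K(u,v)>b$. Concatenating paths and summing over $v$ gives
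$$
\mathbb P\Big[\max_{u\in Q,\,v\in Q'}\bar H^K(u,v)>b\Big]\le2\,\mathbb P\Big[\max_{u\in Q}\bar H^K(u,q^+)>b-CZ^2/T\Big].
$$
The same argument in the reverse order replaces $Q$ by $q^-$. Now integrate against $se^{sb}\,db$ over $\mathbb R$. $\square$

For $T=n$ and $Z=n^{2/3}$, lemma 4.1 and (4.2) give, when $i\ge0$,
$$
\mathbb E\max_{u\in Q,\,v\in Q'}\exp\big(n^{-1/3}\bar H_1(u,v)+n^{-2/3}|z(v-u)|\big)\le Ce^{Ci-|j|}.\tag{4.4}
$$

**Lemma 4.2.** *For all large $n$, all $K\ge1$ and all $v\ge0$,*
$$
\mathbb E\max_{0=u_0\le\dots\le u_K=v}\exp\sum_{k=1}^K\Big(n^{-1/3}\bar H_k(u_{k-1},u_k)+n^{-2/3}|z(u_k-u_{k-1})|\Big)\le e^{C(K+\ell(v)/n)}.
$$

*Proof.* Sum over the cells containing $u_1,\dots,u_K$. Their successive offsets $(i_k,j_k)$ satisfy $i_k\ge0$ and $\sum_ki_k\le\ell(v)/n$. By independence of the layers and (4.4), the expectation is at most
$$
e^{(C+1)\ell(v)/n}\Big(\sum_{i\ge0}\sum_{j\in\mathbb Z}Ce^{-i-|j|}\Big)^K.\qquad\square
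$$

### 4.2 The limit for a fixed number of layers

The directed landscape [DOV] is a random continuous function $\mathcal L(p;p')$ of points $p=(y,t)$ and $p'=(y',t')$ with $t<t'$. Its law is invariant under translations, $1{:}2{:}3$ scaling and shears, where shears act on $\mathcal L+(y-y')^2/(t'-t)$. The variable $\mathcal L(0,0;0,1)$ has the GUE Tracy–Widom law. Almost surely $\mathcal L(y,t;y,t')\to0$ as $t'-t\to0$, locally uniformly [DOV, corollary 10.7].

We use the following theorem of Dauvergne and Virág [DV, theorem 1.7]. There is a constant $c_1>0$ such that, if $p^{(n)}$ is a lattice point nearest to the point with $\ell=nt$ and $z=c_1n^{2/3}y$, then
$$
\frac{\bar H_1(p^{(n)},p'^{(n)})}{\sigma n^{1/3}}\to\mathcal L(p;p')\tag{4.5}
$$
in law, uniformly on compact subsets of $\{t<t'\}$.

Let $\mathcal L_1,\mathcal L_2,\dots$ be independent directed landscapes. Define
$$
\mathcal G_K=\sup\sum_{k=1}^K\mathcal L_k(p_{k-1};p_k),\tag{4.6}
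$$
where the supremum is over points with increasing times, $p_0=(0,0)$ and $p_K=(0,1)$. If the endpoint is changed to $(y,t)$, the supremum has the law of $t^{1/3}\mathcal G_K-y^2/t$. By continuity and the small time property above, the supremum does not change if we also allow $p_{k-1}=p_k$ and give such a term the value zero.

**Lemma 4.3.** *Fix $K$. If $\ell(v_n)/n\to t>0$ and $z(v_n)/(c_1n^{2/3})\to y$, then*
$$
X_n:=\frac{\bar H^K(0,v_n)}{\sigma n^{1/3}}\to t^{1/3}\mathcal G_K-\frac{y^2}t\quad\text{in law.}
$$

*Proof.* By Skorokhod's theorem we may assume that (4.5) holds almost surely in each layer. Let $X$ be the supremum (4.6) with endpoint $(y,t)$. Fixing the intermediate points shows that $\liminf X_n\ge X$. It remains to prove that $\limsup\mathbb P[X_n>b]\le\mathbb P[X\ge b]$ for every $b$.

Let $\varepsilon>0$. By lemma 4.2 and Markov's inequality, there is an $A$ with the following property. Outside an event of probability $\varepsilon$, if $X_n>b$ then the maximizing points $u_k$ lie in the window $0\le\ell\le An$, $|z|\le An^{2/3}$.

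Next we control short segments. Let $\eta\in[n^{-1/2},1]$ be dyadic, and use (4.4) with $\eta n$ in place of $n$. The window meets $O(\eta^{-5/3})$ cells. Hence, outside an event of probability $O(\eta^{-5/3}\exp(-\eta^{-1/6}))$,
$$
n^{-1/3}\bar H_k(u,v)\le\eta^{1/6}-\eta^{-1/3}n^{-2/3}|z(v-u)|\tag{4.7}
$$
for all $k\le K$ and all $u,v$ in the window with $\ell(v-u)\le\eta n$. These probabilities are summable over dyadic $\eta$. So for some $\eta_0>0$ there are events $\mathcal A_n$ of probability at least $1-2\varepsilon$ on which the window property holds and (4.7) holds for all dyadic $\eta\in[n^{-1/2},\eta_0]$.

Suppose that $\mathcal A_n\cap\{X_n>b\}$ occurs infinitely often. Pass to a subsequence of such $n$ along which the rescaled maximizing points converge, say to $p_0,\dots,p_K$. If the $k$th segment has positive limiting duration, its contribution to $X_n$ tends to $\mathcal L_k(p_{k-1};p_k)$. Otherwise (4.7) shows that its contribution has upper limit at most zero, and that it tends to $-\infty$ unless $p_{k-1}=p_k$. Hence $X\ge b$. By Fatou's lemma,
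$$
\limsup\mathbb P[X_n>b]\le\mathbb P[X\ge b]+2\varepsilon.\qquad\square
$$

**Lemma 4.4.** *The constant*
$$
\kappa=\sup_{K\ge1}K^{-2/3}\,\mathbb E\,\mathcal G_K
$$
*lies in $(0,\infty)$, and $K^{-2/3}\mathcal G_K\to\kappa$ in probability.*

*Proof.* Use lemma 4.2 with $v=\lfloor n\xi\rfloor$ and with $n/K$ in place of $n$. Together with lemma 4.3 and Fatou's lemma, this gives $\mathbb E\exp(\sigma K^{1/3}\mathcal G_K)\le e^{CK}$. Hence $\kappa<\infty$. Also $\mathcal G_K\ge\max_{k\le K}\mathcal L_k(0,0;0,1)$, and the mean of this maximum tends to infinity. Hence $\kappa>0$.

Let $S_{ij}$ be the supremum (4.6) from $(0,i)$ to $(0,j)$ through $\mathcal L_{i+1},\dots,\mathcal L_j$. This array is superadditive. It is a stationary function of the independent and identically distributed sequence obtained by translating each $\mathcal L_k$ by $k$ in time. Since $S_{0K}$ has the law of $K^{1/3}\mathcal G_K$, the convergence follows from Kingman's theorem. $\square$

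### 4.3 Proof of theorem 1.3

We first prove the lower bound. Fix $K$, and let $n=K/\epsilon$ and $v=\lfloor n\xi\rfloor$. Monotonicity and concatenation of paths give
$$
n\,h_3(\xi,\epsilon)\ge h_3(v,K)\ge\ell(v)+\mathbb E\bar H^K(0,v).
$$
Here $\ell(v)=n+O(1)$. Since $\bar H^K\ge\bar H_1$, the negative parts of $n^{-1/3}\bar H^K(0,v)$ are uniformly integrable by (4.3). Lemma 4.3 now gives
$$
\liminf_{\epsilon\to0}\epsilon^{-2/3}\big(h_3(\xi,\epsilon)-1\big)\ge\sigma K^{-2/3}\,\mathbb E\,\mathcal G_K.
$$
The supremum of the right hand side over $K$ is $\kappa\sigma$.

For the upper bound put $n=1/\epsilon$ and $\mu=\kappa\sigma/3$. Fix $\delta\in(0,1)$ and $R\ge1$, and let $K$ be large. We use lemma 4.1 with
$$
T=\delta Kn,\qquad Z=\delta Kn^{2/3},\qquad s=\frac R{Kn^{1/3}},
$$
so that $sZ^2/T=R\delta$. Write
$$
m_{ij}=\max_{v\in V_{ij}}\mathbb E\,e^{s\bar H^K(0,v)},\qquad\Sigma=4e^{CR\delta}\sum_{i\ge0}\sum_{j\in\mathbb Z}e^{-R\mu\delta i}\,m_{ij}.
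$$

Split $MK$ layers into $M$ groups of $K$. For paths from $0$ to $\lfloor MKn\xi\rfloor$, sum over the cells in which the path passes from one group to the next. The offsets satisfy $\delta\sum_ki_k\le M$. By independence and lemma 4.1,
$$
\mathbb E\exp\big(s\bar H^{MK}(0,\lfloor MKn\xi\rfloor)\big)\le e^{R\mu M}\,\Sigma^M.
$$
Apply Jensen's inequality and let $M\to\infty$. This gives
$$
\epsilon^{-2/3}\big(h_3(\xi,\epsilon)-1\big)\le\mu+\frac1R\log\Sigma.\tag{4.8}
$$

We need two bounds on $m_{ij}$. For the first, use lemma 4.2 with $bn$ in place of $n$, where $b\ge1$ is fixed so large that $Cb^{-2/3}\le\mu/2$. Jensen's inequality with the exponent $Rb^{1/3}/K\le1$ gives
$$
m_{ij}\le\exp\big(R(C'+\mu\delta i/2-c'\delta|j|)\big),\tag{4.9}
$$
where $C'$ and $c'>0$ depend only on $\xi$. For large $K$ the same bound holds with $s$ and $R$ doubled. So for fixed $i,j,\delta,R$, the variables $e^{s\bar H^K(0,v)}$, $v\in V_{ij}$, are uniformly integrable in $n$ and $K$.

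Lemmas 4.3 and 4.4 therefore give the second bound,
$$
\limsup_{K\to\infty}\limsup_{n\to\infty}m_{ij}\le\exp\big(R\kappa\sigma((i+3)\delta)^{1/3}\big)\le\exp\big(R\mu(2+(i+3)\delta)\big),\tag{4.10}
$$
where we used $t^{1/3}\le(2+t)/3$.

By (4.9) the series defining $\Sigma$ is dominated by a convergent series, so we may take upper limits term by term. Combine (4.9) and (4.10), and use that $\min(1,e^{Rx})\le e^x$ for $R\ge1$. We get
$$
\limsup_{K\to\infty}\limsup_{n\to\infty}\Sigma\le4e^{CR\delta+R\mu(2+3\delta)}\sum_{i\ge0}\sum_{j\in\mathbb Z}e^{C'-\mu\delta i/2-c'\delta|j|}.
$$
The last sum is finite and independent of $R$. Insert this in (4.8), and let $R\to\infty$ and then $\delta\to0$. We obtain
$$
\limsup_{\epsilon\to0}\epsilon^{-2/3}\big(h_3(\xi,\epsilon)-1\big)\le3\mu=\kappa\sigma,
$$
and theorem 1.3 is proved.
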